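\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H^1}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Instability of the Contiguous Vortex-Patch Dipole]{Superexponential Instability of the Contiguous Vortex-Patch Dipole of the 2D Incompressible Euler Equation}
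\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the contiguous vortex-patch dipole, or Sadovskii patch, is nonlinearly orbitally unstable once perturbations may break its mirror symmetry. The instability is faster than any exponential: the shortest time in which a perturbation of size $\delta$ reaches a fixed size is $(2\pi+o(1))\sqrt{\log(1/\delta)}$. All separated patch dipoles sufficiently close to it are unstable as well. The proof reduces the dynamics at the two corners to a one-dimensional wave equation with an unbounded destabilizing potential.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the stability of traveling waves of the planar Euler equation
\begin{equation}\label{eq:euler}
\om_t+u\cdot\nabla\om=0,\qquad u=K*\om,\qquad K(x)=\frac{(-x_2,x_1)}{2\pi|x|^2}.
\end{equation}
The \emph{Sadovskii patch} is a traveling wave with profile $\om_S=\sgn(x_2)\one_D$, in which two patches of opposite vorticity share a segment of the $x_1$-axis. It was computed by Sadovskii \cite{Sad}, and it appears numerically as the end of the family of translating patch pairs \cite{Pie,ST}.

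Existence was proved by Huang--Tong \cite{HT} with a fixed-point method and, independently, by Choi--Jeong--Sim \cite{CJS} by maximizing the kinetic energy. Huang--Tong also showed that the boundary of their patch meets the axis at right angles. Qin--Sim--Woo \cite{QSW} have since proved this, and convexity, for the energy maximizers.

The rigorous results obtained so far point toward stability. Abe--Choi--Jeong--Sim--Woo \cite{ACJSW} proved that the set of energy maximizers is orbitally stable among vorticities that are odd in $x_2$ and nonnegative for $x_2>0$. Del Pino--Musso--Wei \cite{DMW} proved nondegeneracy of a Sadovskii patch in the half-plane, and this was used in \cite{DJMW} to construct colliding vortex rings whose cores converge to it. All these works impose the mirror symmetry. Without it, the Lamb--Chaplygin dipole is known to be spectrally stable \cite{LSZ,NV}. For patch pairs with a narrow gap, on the other hand, computations indicate a loss of stability to asymmetric disturbances \cite{Dri,MK,LW}. To our knowledge, neither stability nor instability in the whole plane has been proved for the Sadovskii patch or for the pairs near it. We show that they are unstable.

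\begin{theorem}\label{thm:informal}
Let $\om_S$ be the Sadovskii patch of \cite{HT}, or any of the energy-maximizing patches of \cite{ACJSW}. There is $\varepsilon_0>0$ with the following property. For every small $\delta>0$ there is a pair of smooth patches, within $L^1$-distance $\delta$ of $\om_S$, whose evolution is at $L^1$-distance more than $\varepsilon_0$ from every translated, rotated and rescaled copy of $\om_S$ at a time
\[
t=(2\pi+o(1))\sqrt{\log(1/\delta)}.
\]
Moreover, every separated patch dipole sufficiently close to $\om_S$ is orbitally unstable.
\end{theorem}

Precise statements are given in Theorems \ref{thm:main} and \ref{thm:pairs}. There we show that the constant $2\pi$ is sharp for a natural measure of the size of the perturbation, and we find the next term of the escape time. We also construct a patch solution that converges to $\om_S$ at the Gaussian rate $\exp(-(1+o(1))t^2/4\pi^2)$ as $t\to-\infty$.

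Nonlinear instability of an Euler flow is usually deduced from an unstable eigenvalue that dominates the rest of the linearized dynamics; see \cite{BGS,Lin}, and \cite{GHS} for patches. The escape time is then of order $\log(1/\delta)$. That approach is not available here, because there is no largest growth rate. The smaller the perturbation, the faster it grows.

The mechanism is located at the corners. At distance $e^{-s}$ from a corner, the steady flow is a hyperbolic strain of strength $s/\pi$. Let $M(s,t)$ be the circulation of the perturbation within that distance. It vanishes for odd perturbations. Otherwise it acts as a point vortex and turns the three interfaces that meet at the corner. The strain then carries more circulation of the same sign inward. To leading order,
\begin{equation}\label{eq:model}
\pi^2M_{tt}=s^2M_{ss}+2sM .
\end{equation}
Since the vorticity is bounded, $|M|\le Ce^{-2s}$. For a perturbation of size $\rho$, this acts as a Dirichlet condition at $s\approx\frac12\log(1/\rho)$. Thus $\rho'/\rho\approx\pi^{-1}\sqrt{\log(1/\rho)}$, which integrates to the time in Theorem \ref{thm:informal}.

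The proof has three parts. First, we derive \eqref{eq:model} from the nonlinear equation, with errors controlled by a weighted $L^1$-norm of the perturbation. We show that this norm can grow quickly only through $M$, and no regularity of the perturbed patch is needed. Second, we follow the top eigenmode of \eqref{eq:model} as the Dirichlet boundary moves, using a spectral gap that comes from the Airy operator. Third, we let the initial size tend to zero. The expansion of the steady flow that we use is of the type introduced by Kiselev--\v Sver\'ak \cite{KS}. Such expansions were applied to the short-time evolution of corners by Elgindi--Jeong \cite{EJ} and Elgindi--Jo \cite{EJo}. The weighted estimate rests on David's theorem on the Cauchy integral \cite{Dav}.

Section \ref{sec:setup} fixes the setting and states the results. Section \ref{sec:wave} derives the wave equation, and Section \ref{sec:growth} analyzes it. The escaping solutions are constructed in Section \ref{sec:escape}. Section \ref{sec:pairs} shows that separated dipoles do accumulate at a Sadovskii patch.

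\section{Perturbations of vortex-patch dipoles}\label{sec:setup}
Solutions of \eqref{eq:euler} are always Yudovich solutions, with $\om\in L^1\cap L^\infty$. They are global, unique, and transported by an area-preserving flow \cite[Chapter 8]{MB}. We use the bound
\begin{equation}\label{eq:Linf}
\big\||x|^{-1}*f\big\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}
\end{equation}
and two standard facts about sequences of solutions bounded in $L^1\cap L^\infty$. A subsequence converges weakly-$*$, at every time, to a solution. If the sequence converges in $L^1$ at one time, then it does so at all times, by uniqueness and conservation of the $L^1$- and $L^2$-norms.

\subsection{Assumptions on the dipole}
\begin{definition}\label{def:dipole}
A \emph{patch dipole} with speed $c>0$ and flux $k\ge0$ is a compactly supported function $\om_*$, odd in $x_2$, such that
\[
\om_*=\one_{\{\psi>k\}}\quad\text{for }x_2>0,\qquad\text{where }\psi=(-\Delta)^{-1}\om_*-cx_2 .
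\]
A \emph{Sadovskii patch} is a patch dipole $\sgn(x_2)\one_D$ with $k=0$, where $D$ is the interior of a $C^1$ Jordan curve that is $C^2$ off the $x_1$-axis and meets this axis at exactly two points, at right angles.
\end{definition}

The solution of \cite[Theorem 2.2]{HT} is a Sadovskii patch in this sense. So is every energy maximizer, by \cite[Theorems 1.1, 1.3 and 1.5]{QSW}. If $k>0$, the two patches are a positive distance apart, since $\psi=0$ on the axis.

We fix a Sadovskii patch $\om_S$, with speed $c_S$ and stream function $\psi_S$. A patch dipole is \emph{$\eta$-close} if
\[
\|\om_*-\om_S\|_{L^1}+|c-c_S|+k\le\eta .
\]
We treat all $\eta$-close dipoles at once, including $\om_S$ itself. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $\om_S$. The \emph{orbit} of $\om_*$ is
\[
\cO(\om_*)=\{b\,\om_*\circ g:\ b\in\R,\ g\text{ a similarity of }\R^2\}.
\]
It consists of traveling waves. It is closed in $L^1$, because the parameters of a sequence with a nonzero $L^1$-limit stay in a compact set. We call $\om_*$ \emph{orbitally unstable} if there is $\varepsilon>0$ such that some solutions with $|\om|\le1$, starting arbitrarily close to $\om_*$ in $L^1$, reach $L^1$-distance $\varepsilon$ from $\cO(\om_*)$.

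\subsection{Reformulation of the problem}
From now on we use the frame moving with the dipole, and consider solutions with $|\om|\le1$. Write
\[
u_*=(\partial_2\psi,-\partial_1\psi),\qquad w=\om-\om_*,\qquad v=K*w .
\]
Then $\om$ is transported by $u_*+v$. Since $\om_*$ is steady, every $g\in C_c^\infty(\R^2)$ satisfies
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\int wg=\int w\,u_*\cdot\nabla g+\int\om_*\,v\cdot\nabla g+\int w\,v\cdot\nabla g .
\end{equation}
We measure the perturbation by
\[
\mu=\|w\|_{L^1},\qquad X=\int\Psi|w|,\qquad \cN(w)=\mu+X^{1/2},\qquad\text{where }\Psi=\big||\psi|-k\big| .
\]
Displacing the interfaces by a distance $\delta$ gives $\cN(w)=O(\delta)$. The weight $\Psi$ is useful because $X$ has no linear source term.

\begin{lemma}\label{lem:X}
If $X(0)<\infty$, then $X$ is locally Lipschitz in time and $|X'|\le\int|w||v||\nabla\psi|$.
\end{lemma}
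\begin{proof}
Along a particle path, $\om$ is constant and $\psi$ has derivative $v\cdot\nabla\psi$. The function $\om_*$ is locally constant on $\{\Psi\ne0\}$, so $|w|$ can jump along the path only when $\Psi=0$. Hence $\Psi|w|$ is Lipschitz along the path, and its derivative is at most $|w||v||\nabla\psi|$ in absolute value. Integrate over all particles.
\end{proof}

\subsection{Main results}
Define the \emph{escape time} $T_\varepsilon(\delta)$ as the infimum of all $t\ge0$ for which some solution with $|\om|\le1$ satisfies
\[
\cN(\om(0)-\om_S)\le\delta,\qquad \dist_{L^1}(\om(t),\cO(\om_S))>\varepsilon .
\]
Let $-\zeta_1>-\zeta_2$ be the first two zeros of the Airy function, so that $\zeta_1=2.338\ldots$

\begin{theorem}\label{thm:main}
Let $\om_S=\sgn(x_2)\one_D$ be a Sadovskii patch.
\begin{enumerate}
\item There is a solution $\om(t)=\one_{D_+(t)}-\one_{D_-(t)}$, with disjoint sets $D_\pm(t)$ of area $|D|/2$, such that $\om(0)\notin\cO(\om_S)$ and
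\[
\|\om(t)-\om_S\|_{L^1}=\exp\Big(-(1+o(1))\frac{t^2}{4\pi^2}\Big)\qquad\text{as }t\to-\infty .
\]
\item The patch $\om_S$ is orbitally unstable. There is $\varepsilon_0>0$ such that, for each $\varepsilon\in(0,\varepsilon_0]$,
\[
T_\varepsilon(\delta)=2\pi\Big(\log\frac1\delta\Big)^{1/2}+(3\pi\zeta_1+o(1))\Big(\log\frac1\delta\Big)^{1/6}\qquad\text{as }\delta\to0 .
\]
The same formula holds if the data are required to lie in $C_c^\infty$, or to be pairs of disjoint smooth patches.
\end{enumerate}
\end{theorem}

For small perturbations supported in a fixed horizontal strip, $\mu\le\cN(w)\le C\mu^{1/2}$. So for such data the escape time is also of exact order $\sqrt{\log(1/\delta)}$ when $\delta$ is measured in $L^1$.

\begin{theorem}\label{thm:pairs}
For every Sadovskii patch $\om_S$ there is $\eta>0$ such that every $\eta$-close patch dipole $\om_*$ with $k>0$ is orbitally unstable. There is a solution, equimeasurable with $\om_*$, such that $\om(0)\notin\cO(\om_*)$ and, for all sufficiently negative $t$,
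\[
\frac1t\log\|\om(t)-\om_*\|_{L^1}=\frac1\pi\Big(\log\frac1k\Big)^{1/2}+O\Big(\Big(\log\frac1k\Big)^{1/6}\Big).
\]
For at least one energy-maximizing $\om_S$, there are $\eta$-close dipoles with $k>0$ for every $\eta>0$.
\end{theorem}

The constants $\varepsilon_0$ and $\eta$ are not explicit, and we make no claim about the solution after it has escaped.

\section{A wave-equation formulation}\label{sec:wave}
Throughout, we write
\[
a=\frac1\pi,\qquad L_k=\frac12\log\frac1k,\qquad \hat s=\min\{s,L_k\},
\]
with $L_k=\infty$ if $k=0$.

\subsection{The steady flow near a corner}
We shall find a front stagnation point $p_+$ and a rear one $p_-$ on the axis. At $p_+$ we use the coordinate $z=x-p_+$. At $p_-$ we let $z$ be $x-p_-$ rotated by $\pi/2$. In both cases we write $z=e^{-\sigma}(\cos\theta,\sin\theta)$ and put
\[
\Theta(\sigma)=-\frac1{2\pi}\int_0^{2\pi}\om_*\sin2\theta\dd\theta .
\]
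Oddness gives $\int_0^{2\pi}\om_*\cos2\theta\dd\theta=0$.

\begin{proposition}\label{prop:base}
There are $\eta>0$, $s_0\ge3$ and a disc $B$ such that every $\eta$-close dipole is supported in $B$ and has stagnation points $p_\pm$ on the axis with the following properties. The two \emph{corner discs} $\{\sigma\ge s_0-2\}$ are disjoint, and:
\begin{enumerate}
\item For $s_0-2\le\sigma\le L_k+1$,
\[
u_*=a\sigma(-z_1,z_2)+O(|z|),\qquad \psi=-a\sigma z_1z_2+O(|z|^2),\qquad\Theta=a+O(\sigma^{-2}).
\]
\item If $k>0$, then $\Psi\ge k/2$ for $\sigma\ge L_k+2\log L_k$.
\item There is a closed connected set $\Gamma$, containing the axis and $\{\Psi=0\}$, such that $\cH(\Gamma\cap B(\xi,r))\simeq r$ for all $\xi\in\Gamma$ and $r>0$. With $d=\dist(\cdot,\Gamma)$,
\[
|\nabla\psi|\lesssim\gamma,\qquad\Psi\gtrsim\gamma d\qquad\text{in }\R^2,
\]
where $\gamma=\hat\sigma|z|$ in the corner discs and $\gamma=1$ elsewhere.
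\end{enumerate}
\end{proposition}

\begin{proof}
By the maximum principle, $\{\psi_S=0\}$ is the union of $\partial D$ and the axis. By Hopf's lemma, $\nabla\psi_S\neq0$ on this set away from the two corners. The same lemma shows that on the axis $\partial_2\psi_S$ is positive between the corners and negative beyond them. Also $\nabla\psi_S$ is uniformly continuous and tends to $(0,-c_S)$ at infinity. By \eqref{eq:Linf},
\begin{equation}\label{eq:close}
\|\nabla(\psi-\psi_S)\|_{L^\infty}+\|(\psi-\psi_S)/x_2\|_{L^\infty}\lesssim\eta^{1/2}.
\end{equation}
So for small $\eta$ the support of $\om_*$ lies in a fixed disc, and $\nabla\psi$ has zeros $p_\pm$ on the axis that tend to the corners as $\eta\to0$.

In complex notation,
\[
\overline{u_*}(z)=\frac1{2\pi i}\int\om_*(y)\Big(\frac1{z-y}+\frac1y\Big)\dd y .
\]
The region $|y|\le2|z|$ contributes $O(|z|)$. Elsewhere the bracket equals $-z/y^2+O(|z|^2/|y|^3)$. Hence, for $\sigma\ge0$,
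\begin{equation}\label{eq:key}
u_*=\Lambda(\sigma)(-z_1,z_2)+O(|z|),\qquad \psi=-\Lambda(\sigma)z_1z_2+O(|z|^2),\qquad\Lambda(\sigma)=\int_0^\sigma\Theta .
\end{equation}
The second formula follows by integrating the first along rays, using $|\Theta|\le1$.

Suppose that $\sigma\le L_k+1$, so that $k\le e^2|z|^2$, and that $\Lambda(\sigma)>0$. Wherever $\Lambda|\sin2\theta|$ exceeds a fixed constant, \eqref{eq:key} gives $|\psi|>k$ and $\sgn\psi=-\sgn\sin2\theta$. At such points $-\om_*\sin2\theta$ equals $|\sin2\theta|$ in two quadrants and $0$ in the other two. Therefore
\begin{equation}\label{eq:Theta}
\Lambda'=\Theta=a+O(\Lambda^{-2}).
\end{equation}
In particular, $\Lambda'\ge a/2$ once $\Lambda$ exceeds a fixed number $\Lambda_0$. For $\om_S$ the right angles give $\Theta\to a$, so $\Lambda(s_1)>2\Lambda_0$ for some $s_1$. For small $\eta$, every $\eta$-close dipole then has $\Lambda(s_1)>\Lambda_0$. Integrating \eqref{eq:Theta} gives $\Lambda=a\sigma+O(1)$ on $[s_1,L_k+1]$, which proves (1).

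For $\sigma\ge L_k+2\log L_k$ we have $|\psi|\lesssim\sigma e^{-2\sigma}\lesssim kL_k^{-3}$. This proves (2) and shows that $\Theta=0$ there. Thus $\Lambda\simeq\hat\sigma$ for all $\sigma\ge s_1$.

For (3), let $r(x)=\min\{1,|x-p_+|,|x-p_-|\}$. Let $U$ be the union of the corner discs and a thin neighborhood, of fixed width, of $\{\psi_S=0\}$. Choose $s_0$ large, then the width small, and then $\eta$ small. Using \eqref{eq:key} in the corner discs and \eqref{eq:close} outside, we find a fixed small $\epsilon_1>0$ such that, for $x\in U\setminus\{p_\pm\}$,
\begin{equation}\label{eq:flat}
|\nabla\psi(x)|\simeq\gamma(x),\qquad|\nabla\psi-\nabla\psi(x)|\le\tfrac12|\nabla\psi(x)|\quad\text{in }B(x,\epsilon_1r(x)).
\end{equation}
Outside $U$ we have $|\nabla\psi|\lesssim1$ and $\Psi\gtrsim|x_2|\gtrsim1$.

Cover $\{\Psi=0\}\setminus\{p_\pm\}$ by discs as in \eqref{eq:flat} with bounded overlap. In each disc, each level set $\{\psi=\pm k\}$ lies on a Lipschitz graph of length comparable to the radius. Join each graph to the axis, by a circular arc about $p_\pm$ if the disc is centered in a corner disc, and by a vertical segment otherwise. Let $\Gamma$ be the union of all these pieces and the axis. Each small dyadic annulus about $p_\pm$ meets a bounded number of pieces, and so does each unit disc with the corner discs removed. This gives the upper bound on $\cH(\Gamma\cap B(\xi,r))$. The lower bound holds because $\Gamma$ is connected and unbounded.

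Finally, $d\le|x_2|$, which gives $\Psi\gtrsim\gamma d$ outside $U$ and $d\lesssim r$ in $U$. For $x\in U$, the function $\psi$ omits the values $\pm k$ in $B(x,d(x))$. Following the line through $x$ in the direction $\nabla\psi(x)$, we get from \eqref{eq:flat} that $\Psi(x)\ge\frac12|\nabla\psi(x)|\min\{d,\epsilon_1r\}\gtrsim\gamma d$.
\end{proof}

The regularity of $\Gamma$ implies, by a covering argument, that
\begin{equation}\label{eq:area}
|\{x\in B(\xi,r):d(x)\le h\}|\lesssim rh\qquad(\xi\in\Gamma,\ r,h>0).
\end{equation}
It also gives the following estimate, which is proved in Appendix \ref{app}. It is essential that no logarithm is lost.

\begin{lemma}\label{lem:trace}
If $f\in L^1(\R^2)$ and $|f|\le2$, then $\int|f|\,|K*f|\lesssim\int d\,|f|$.
\end{lemma}

\subsection{The circulation near a corner}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. At each of $p_\pm$, and for $s\ge s_0$, define
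\[
M(s)=\int w\,\chi(\sigma-s)\dd x,\qquad Q(s)=\int w\,\chi'(\sigma-s)\cos2\theta\dd x .
\]
Let $A_s=\{s\le\sigma\le s+1\}$ and $\tilde A_s=\{s-1\le\sigma\le s+2\}$, and set
\[
\nu(s)=\int_{A_s}|w|\dd x,\qquad q(s)=\int_{\R^2}e^{-|\sigma-s|}|w|\dd x .
\]
Then $|Q|+|M_s|\lesssim\nu\lesssim q$.

Split the integral $K*w$ into the parts inside, on, and outside $\tilde A_s$. In the inner part replace $K(z-z')$ by $K(z)$, with error $O(|z'|/|z|^2)$. In the outer part use $|K(z-z')|\lesssim1/|z'|$. This gives
\begin{equation}\label{eq:v}
v=M(s)K(z)+K*(w\one_{\tilde A_s})+O(e^sq(s))\qquad\text{on }A_s .
\end{equation}

\begin{lemma}\label{lem:basic}
We have
\begin{equation}\label{eq:nu}
\int_{s_0}^\infty\hat s\,\nu^2\dd s\lesssim X,\qquad\int_{s_0}^\infty\hat s\,q^2\dd s\lesssim X+\mu^2,
\end{equation}
and
\begin{equation}\label{eq:Xprime}
|X'|\lesssim X+\mu^2+\sum_{p_\pm}\int_{s_0}^\infty\hat s\,\nu\,|M|\dd s .
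\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:base}(3) and \eqref{eq:area}, the set $A_s\cap\{\Psi\le h\}$ has area $O(h/\hat s)$. So $\nu(s)\lesssim h/\hat s+h^{-1}\int_{A_s}\Psi|w|$. Optimizing in $h$ gives $\hat s\nu^2\lesssim\int_{A_s}\Psi|w|$, and the first bound follows. The second follows from Young's inequality, because
\[
q(s)\lesssim e^{-s}\mu+\int_{s_0}^\infty e^{-|s-s'|}\nu(s')\dd s',\qquad \hat s\le(1+|s-s'|)\,\hat s' .
\]

On $A_s$ we have $|\nabla\psi|\lesssim\hat se^{-s}$, and on $\tilde A_s$ we have $\hat se^{-s}d\lesssim\Psi$. By \eqref{eq:v} and Lemma \ref{lem:trace},
\[
\int_{A_s}|w||v||\nabla\psi|\lesssim\hat s\,\nu\,(|M|+q)+\int_{\tilde A_s}\Psi|w| .
\]
Integrating in $s$ controls the regions $\{\sigma\ge s_0+1\}$. In the remaining region, $v=K*(w\one_V)+O(\mu)$, where $V$ is the complement of the two discs $\{\sigma>s_0+2\}$. Since $d\lesssim\Psi$ on $V$, Lemma \ref{lem:trace} shows that this region contributes $O(X+\mu^2)$. Now apply Lemma \ref{lem:X}.
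\end{proof}

The next lemma is the rigorous form of \eqref{eq:model}.

\begin{lemma}\label{lem:MQ}
For $s_0\le s\le L_k$,
\[
M_t=asQ+E_1,\qquad Q_t=asM_{ss}+2aM+E_2,
\]
where $|E_1|+|E_2|\lesssim q+s^{-2}\mu+e^{2s}(X+\mu^2)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:weak} to $g_1=\chi(\sigma-s)$ and $g_2=\chi'(\sigma-s)\cos2\theta$. Their gradients are supported in $A_s$, and $|\nabla^jg_i|\lesssim e^{js}$ for $j=1,2$. By the usual symmetrization, the last term of \eqref{eq:weak} is
\[
\frac12\iint w(x)w(x')K(x-x')\cdot(\nabla g_i(x)-\nabla g_i(x'))\dd x\dd x'=O(e^{2s}\mu^2).
\]

For the first term, Proposition \ref{prop:base}(1) gives $u_*\cdot\nabla\sigma=as\cos2\theta+O(1)$ and $u_*\cdot\nabla\theta=as\sin2\theta+O(1)$ on $A_s$. Hence
\[
u_*\cdot\nabla g_1=asg_2+O(1),\qquad u_*\cdot\nabla g_2=as\chi''(\sigma-s)+O(1+s\sin^22\theta).
\]
Since $e^{2s}k\le1$, the expansion of $\psi$ gives $s|\sin2\theta|\lesssim1+e^{2s}\Psi$. So the first term equals $asQ$ for $g_1$ and $asM_{ss}$ for $g_2$, up to $O(\nu+e^{2s}X)$.

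In the middle term insert \eqref{eq:v}. The last two terms of \eqref{eq:v} have $L^1(A_s)$-norm $O(e^{-s}q)$, so they contribute $O(q)$. Moreover, $K(z)\cdot\nabla=(2\pi|z|^2)^{-1}\partial_\theta$. This operator annihilates $g_1$, while
\[
\int\om_*K(z)\cdot\nabla g_2\dd x=2\int\chi'(\sigma-s)\Theta(\sigma)\dd\sigma=2a+O(s^{-2}).
\]
Since $|M|\le\mu$, the lemma follows.
\end{proof}

\subsection{A system on the half-line}
To an amplitude $\rho=e^{-\ell}$, with $\ell$ large, we attach the cutoff
\begin{equation}\label{eq:L}
L=L(\ell)=\min\{L_k,\ \ell/2-\log\ell\}.
\end{equation}
Thus $e^{2L}\rho\le L^{-2}$, and $e^{2L}\rho\simeq L^{-2}$ if $L<L_k$. In what follows $L$ is always larger than a constant depending only on $\om_S$. This amounts to taking $\ell$ large and $\eta$ small.

Fix a smooth function $\kappa$ on $(0,\infty)$ with $0\le\kappa(s)\le s$, with $\kappa=0$ for $s\le s_0$, and with $\kappa=s$ for $s\ge s_0+1$. For $y\ge0$ put
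\[
m(y)=\kappa(s)M(s),\qquad n(y)=as\kappa(s)Q(s),\qquad s=Le^{-y}.
\]
These functions are smooth and vanish for large $y$. We regard them as $\R^2$-valued, with one component for each of $p_\pm$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and pairing of $L^2((0,\infty),\mathrm dy)$; note that $|\mathrm dy|=\mathrm ds/s$. Define
\[
Z_L(w)=\|m\|+L^{1/2}(X^{1/2}+\mu_0),\qquad\mu_0=(\|\om\|_{L^1}-\|\om_*\|_{L^1})_+ .
\]
The number $\mu_0\le\mu$ is constant in time. From \eqref{eq:nu} and $|M|+|Q|\lesssim\mu$ we get
\begin{equation}\label{eq:trivial}
\|m\|\lesssim L\mu,\qquad\|m_y\|\lesssim L(X^{1/2}+\mu),\qquad\|n\|\lesssim\min\{LX^{1/2},L^2\mu\}.
\end{equation}

\begin{proposition}\label{prop:system}
Let $\ell(t)$ be Lipschitz, and let $\rho(t)$ and $L(t)$ be as in \eqref{eq:L}. Suppose that on a time interval
\begin{equation}\label{eq:boot}
|L'|\le L^{1/2},\qquad Z_L(w)\le\rho\log^2L .
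\end{equation}
Then on this interval $\cN(w)\le\rho$ and
\begin{equation}\label{eq:system}
m_t=n+F_1,\qquad n_t=a^2(m_{yy}+2Le^{-y}m)+F_2+\partial_yF_3,
\end{equation}
with
\begin{gather}
\|F_1\|+L^{-1/2}\|F_2\|+\|F_3\|+\big|m|_{y=0}\big|\lesssim\rho\log^3L,\label{eq:F}\\
|X'|\lesssim L^{-1}\rho^2\log^6L+X^{1/2}\|m\| .\label{eq:Xm}
\end{gather}
\end{proposition}

\begin{proof}
Put $R=L^{-1/2}\rho\log^2L$ and $L^+=L+2\log L$. Then $X^{1/2}+\mu_0\le R$ and $e^{2L}R\le L^{-2}$. We first claim that
\begin{equation}\label{eq:inner}
\int_{\{\sigma\ge L^+\}}|w|\lesssim\frac RL,\qquad\int_{L^+}^\infty\hat s\,\nu|M|\dd s\lesssim\frac{R^2}L .
\end{equation}
If $L<L_k$, both bounds follow from $\int_{\{\sigma\ge s\}}|w|\lesssim e^{-2s}$ and $e^{-2L^+}\simeq\rho L^{-2}$. If $L=L_k$, Proposition \ref{prop:base}(2) bounds the first integral by $2X/k\le2e^{2L}R^2$. The second integral is then at most $L$ times the square of the first. This proves \eqref{eq:inner}.

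By \eqref{eq:nu}, \eqref{eq:inner} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:wall}
\int_{\{\sigma\ge L\}}|w|\lesssim R\Big(\frac{\log L}L\Big)^{1/2},\qquad\int_{\{\sigma\ge s_0+1\}}|w|\lesssim R(\log L)^{1/2}.
\end{equation}
On the rest of $B$, the integral of $|w|$ is $O(X^{1/2})$, by the argument used for $\nu$. Outside $B$,
\[
\int_{B^c}|w|=\|\om\|_{L^1}-\int_B|\om|\le\mu_0+\int_B|w| .
\]
Hence $\mu\lesssim R\log L$, and so $\cN(w)\le\rho$. The first bound in \eqref{eq:wall} gives the estimate for $m|_{y=0}=LM(L)$.

Next we split the integral in \eqref{eq:Xprime}. The part over $[s_0,L]$ is $O(X^{1/2}(\|m\|+\mu))$ by \eqref{eq:nu}. The part over $[L,L^+]$ is $O(R^2\log L)$ by \eqref{eq:wall}. The rest is bounded in \eqref{eq:inner}. This proves \eqref{eq:Xm}.

Finally, Lemma \ref{lem:MQ} gives \eqref{eq:system} with
\[
F_1=\kappa E_1-\frac{L'}Lm_y,\qquad F_2=as\kappa E_2+a^2(s^2\kappa M_{ss}-m_{yy}),\qquad F_3=-\frac{L'}Ln .
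\]
Since $\partial_y=-s\partial_s$, we have $|s^2\kappa M_{ss}-m_{yy}|\lesssim s^2|M_s|+s|M|$. Also
\[
\int_{s_0}^Ls(|E_1|^2+|E_2|^2)\dd s\lesssim X+\mu^2+Le^{4L}(X+\mu^2)^2\lesssim R^2\log^2L .
\]
With \eqref{eq:nu} and \eqref{eq:trivial}, this yields $\|F_1\|+\|F_3\|\lesssim L^{1/2}R\log L$ and $\|F_2\|\lesssim LR\log L$. These are the remaining bounds in \eqref{eq:F}.
\end{proof}

\section{Growth of a perturbation}\label{sec:growth}
We now show that \eqref{eq:system} is dominated by its top eigenmode. Its growth rate is of order $L^{1/2}$, and the gap to the next rate is of order $L^{1/6}$. We work on time intervals of length $L^{-1/8}$. They are long enough for the gap to act and short enough for the errors to stay small.

\subsection{The spectral gap}
Let $\cL_L=a^2(\partial_y^2+2Le^{-y})$, with domain $H^2\cap H_0^1(0,\infty)$.

\begin{lemma}\label{lem:spec}
For large $L$, the two highest points of the spectrum of $\cL_L$ are simple eigenvalues $\lambda_L^2>\tilde\lambda_L^2$, where
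\begin{equation}\label{eq:lambda}
\lambda_L=a\Big((2L)^{1/2}-\frac{\zeta_1+o(1)}2(2L)^{1/6}\Big),
\end{equation}
and the same formula holds for $\tilde\lambda_L$ with $\zeta_2$. The positive normalized top eigenfunction $\Phi_L$ satisfies
\begin{equation}\label{eq:Phi}
\|\Phi_L'\|+|\Phi_L'(0)|\lesssim L^{1/2},\qquad\int_0^{L^{-1/3}}\Phi_L\dd y\gtrsim L^{-1/6}.
\end{equation}
If $|\bar L-L|\le L^{3/8}$, then $\|\Phi_{\bar L}-\Phi_L\|\lesssim L^{-7/24}$ and $|\lambda_{\bar L}-\lambda_L|\lesssim L^{-1/8}$.
\end{lemma}

\begin{proof}
With $h=(2L)^{-1/3}$ and $y=h\xi$,
\[
2a^2L-\cL_L=a^2(2L)^{2/3}(-\partial_\xi^2+V_h),\qquad V_h=(1-e^{-h\xi})/h .
\]
As $h\downarrow0$, $V_h$ increases to $\xi$. The Dirichlet operator $-\partial_\xi^2+\xi$ has lowest eigenvalues $\zeta_1,\zeta_2$. So the first two min-max values of $-\partial_\xi^2+V_h$ are at most $\zeta_1,\zeta_2$. They lie below the essential spectrum $[1/h,\infty)$ and are therefore eigenvalues. The normalized eigenfunctions $\varphi$ satisfy $\int(\varphi'^2+V_h\varphi^2)\le\zeta_2$, so they are precompact in $L^2$ as $h\to0$. By lower semicontinuity and the min-max principle, the eigenvalues converge to $\zeta_1,\zeta_2$, and the ground state converges to a positive multiple of $\mathrm{Ai}(\xi-\zeta_1)$. This gives \eqref{eq:lambda} and the second bound in \eqref{eq:Phi}.

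Multiplying the eigenvalue equation by $\Phi_L$ and by $\Phi_L'$ gives $\|\Phi_L'\|^2\le2L$ and $\Phi_L'(0)^2=2L\int e^{-y}\Phi_L^2$. The last assertion is standard perturbation theory: $\cL_{\bar L}-\cL_L$ has norm $O(L^{3/8})$, while $\lambda_L^2-\tilde\lambda_L^2\simeq L^{2/3}$.
\end{proof}

The amplitude of the growing mode is
\[
\alpha_L(w)=\tfrac12\la m+n/\lambda_L,\Phi_L\ra\in\R^2 .
\]
By \eqref{eq:trivial},
\begin{equation}\label{eq:alpha}
|\alpha_L(w)|\lesssim\|m\|+L^{-1/2}\|n\|\lesssim\min\{Z_L(w),L^{3/2}\mu\}.
\end{equation}

\subsection{The forced wave equation}
The function $m$ satisfies the Dirichlet condition only approximately, so the next estimate must allow boundary forcing.

\begin{lemma}\label{lem:forced}
Fix a large $L$, omit it from the subscripts, and let $\tau=L^{-1/8}$. Suppose that $m,n$ solve \eqref{eq:system} on $[0,\tau]$, and that the left side of \eqref{eq:F} is at most $He^{\lambda t}$. Then $\alpha=\frac12\la m+n/\lambda,\Phi\ra$ and $m$ satisfy
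\begin{align}
|\alpha(t)-e^{\lambda t}\alpha(0)|&\lesssim\tau He^{\lambda t},\label{eq:f1}\\
\|m(t)\|&\lesssim e^{\lambda t}\big(|\alpha(0)|+L^{-5/96}H\big)+e^{\tilde\lambda t}\big(\|m(0)\|+L^{-1/2}\|n(0)\|\big).\label{eq:f2}
\end{align}
\end{lemma}

\begin{proof}
We treat the two components separately. Integration by parts gives
\[
\alpha'=\lambda\alpha+\frac12\la F_1,\Phi\ra+\frac1{2\lambda}\big(\la F_2,\Phi\ra-\la F_3,\Phi'\ra+a^2\Phi'(0)\,m|_{y=0}\big).
\]
Now \eqref{eq:f1} follows from \eqref{eq:Phi}.

Define $\cC(t)=\cosh(t\sqrt\cL)$ and $\cS(t)=\sinh(t\sqrt\cL)/\sqrt\cL$ by the spectral theorem. Their norms are at most $e^{\lambda t}$ and $e^{\lambda t}/\lambda$. On $\Phi^\perp$ the same bounds hold with $\tilde\lambda$. Hence $\cC(t)m(0)+\cS(t)n(0)$ is bounded by the right side of \eqref{eq:f2}. Let $g$ be a unit vector with bounded spectral support; such vectors are dense in the unit sphere. Duhamel's formula reads
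\begin{multline}\label{eq:duhamel}
\la m(t)-\cC(t)m(0)-\cS(t)n(0),g\ra\\
=\int_0^t\Big(\la F_1,\cC g\ra+\la F_2,\cS g\ra-\la F_3,\partial_y\cS g\ra+a^2(m\,\partial_y\cS g)|_{y=0}\Big)\dd t',
\end{multline}
where $\cC$ and $\cS$ in the integral are evaluated at $t-t'$.

Put $h(t)=e^{-\lambda t}\cS(t)g$ and $P=\lambda^2-\cL\ge0$. Then $\|h\|\le1/\lambda$ and
\[
h_{tt}+2\lambda h_t+Ph=0,\qquad h|_{t=0}=0,\qquad h_t|_{t=0}=g .
\]
Multiplying by $h_t$, and then by $h$, gives
\[
\|h_t\|^2+\la Ph,h\ra+4\lambda\int_0^t\|h_t\|^2=1,\qquad\int_0^\tau\la Ph,h\ra\lesssim\frac1\lambda .
\]
Moreover,
\[
a^2\|h_y\|^2\le\la Ph,h\ra+(2a^2L-\lambda^2)\|h\|^2\lesssim\la Ph,h\ra+L^{-1/3}.
\]
Therefore $\|h_y\|\lesssim1$ and $\int_0^\tau\|h_y\|^2\lesssim L^{-11/24}$. In particular, the first three terms in \eqref{eq:duhamel} contribute $O(\tau He^{\lambda t})$.

For the boundary term, multiply the equation for $h$ by $h_y$. This gives the Rellich identity
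\[
\frac{a^2}2h_y^2\big|_{y=0}=a^2L\int_0^\infty e^{-y}h^2\dd y-\frac{\mathrm d}{\mathrm dt}\la h_t,h_y\ra-2\lambda\la h_t,h_y\ra .
\]
Consequently,
\[
\int_0^\tau h_y^2\big|_{y=0}\dd t\lesssim1+\lambda^{1/2}L^{-11/48}\lesssim L^{1/48}.
\]
By Cauchy--Schwarz, the boundary term contributes at most $C\tau^{1/2}L^{1/96}He^{\lambda t}=CL^{-5/96}He^{\lambda t}$.
\end{proof}

\subsection{One step of the nonlinear evolution}
\begin{proposition}\label{prop:step}
There is a constant $L_*$ with the following property. Let $\rho_0=e^{-\ell_0}$, and suppose that $\bar L=L(\ell_0)\ge L_*$. Let $\lambda=\lambda_{\bar L}$, $\tilde\lambda=\tilde\lambda_{\bar L}$, $\tau=\bar L^{-1/8}$ and $b\in[\frac12,\log\bar L]$. For $0\le t\le\tau$ set
\[
\rho(t)=e^{-\ell(t)}=\rho_0e^{\lambda t}b^{t/\tau},\qquad L(t)=L(\ell(t)),
\]
and write $Z(t)=Z_{L(t)}(w(t))$ and $\alpha(t)=\alpha_{L(t)}(w(t))$. If $Z(0)\le\rho_0\log\bar L$, then on $[0,\tau]$ we have $\cN(w(t))\le\rho(t)$ and
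\begin{align}
Z(t)&\lesssim e^{\lambda t}\big(|\alpha(0)|+\bar L^{-1/20}\rho_0\big)+e^{\tilde\lambda t}Z(0),\label{eq:s1}\\
|\alpha(t)-e^{\lambda t}\alpha(0)|&\lesssim\bar L^{-1/20}\rho_0e^{\lambda t}.\label{eq:s2}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:L} and \eqref{eq:lambda}, $0\le-L'\le L^{1/2}$, and so $|L-\bar L|\le\bar L^{3/8}$. Consider the maximal initial subinterval of $[0,\tau]$ on which $Z\le\rho\log^2L$. Proposition \ref{prop:system} applies there. In \eqref{eq:system} replace $L$ by $\bar L$ in the potential. This adds to $F_2$ a term of norm $O(\bar L^{3/8}\|m\|)$, which is consistent with \eqref{eq:F}. Since $\rho(t)\le\rho_0e^{\lambda t}\log\bar L$, Lemma \ref{lem:forced} applies with $H=C\rho_0\log^4\bar L$.

Because $5/96>1/20$, estimates \eqref{eq:f2} and \eqref{eq:alpha} bound $\|m(t)\|$ by the right side of \eqref{eq:s1}. Integrating \eqref{eq:Xm} gives
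\[
\bar L^{1/2}X(t)^{1/2}\lesssim\bar L^{1/2}X(0)^{1/2}+\lambda^{-1/2}He^{\lambda t}+\bar L^{1/2}\int_0^t\|m\|\dd t' .
\]
Since $\lambda\simeq\tilde\lambda\simeq\bar L^{1/2}$ and $\mu_0$ is constant, \eqref{eq:s1} follows. It implies $Z(t)\lesssim\rho(t)\log L(t)$. For large $L_*$ this is strictly better than the bound we assumed. By continuity, the subinterval is all of $[0,\tau]$.

Finally, by Lemma \ref{lem:spec} and \eqref{eq:alpha}, replacing $(\lambda_{L(t)},\Phi_{L(t)})$ by $(\lambda,\Phi_{\bar L})$ changes $\alpha(t)$ by $O(\bar L^{-7/24}Z(t))$. So \eqref{eq:s2} follows from \eqref{eq:f1}.
\end{proof}

In any sequence of such steps, $\ell$ is piecewise linear and satisfies
\begin{equation}\label{eq:ode}
-\ell'=\lambda_{L(\ell)}+O(L(\ell)^{1/7}).
\end{equation}
If $k=0$, this reads $-\pi\ell'=\ell^{1/2}-(\zeta_1/2+o(1))\ell^{1/6}$. The time needed to descend from a large value $\ell$ to any fixed level is then
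\begin{equation}\label{eq:time}
2\pi\ell^{1/2}+(3\pi\zeta_1+o(1))\ell^{1/6}.
\end{equation}

\section{Existence of an escaping solution}\label{sec:escape}
We enlarge $L_*$ when necessary, and then take $\eta$ so small that $L_k>L_*$.

\subsection{The initial perturbation}
We excite the growing mode by twisting the dipole slightly about its front stagnation point.

\begin{lemma}\label{lem:data}
Let $\rho=e^{-\ell}$ and $L=L(\ell)\ge L_*$. There is a rearrangement $\om$ of $\om_*$ such that $|\alpha_L(w)|=\rho$ and $Z_L(w)\le\rho\log L$.
\end{lemma}

\begin{proof}
In the coordinates at $p_+$, put
\[
\om(\sigma,\theta)=\om_*(\sigma,\theta-\vartheta(\sigma)),\qquad\vartheta(\sigma)=\beta e^{2\sigma}\one_{[L-L^{2/3},L+1]}(\sigma),
\]
where $0\le\beta\lesssim\rho L^{-4/3}$. Then $\vartheta$ is small. The mean of $w$ on every circle about $p_+$ is zero, so $m=0$. Also $\mu_0=0$.

If $w\ne0$ at a point, then a circular arc of length at most $\vartheta|z|$ joins this point to $\{\Psi=0\}$. So at such a point of $A_s$ we have $d\lesssim\beta e^s$ and $\Psi\lesssim L\beta$. By \eqref{eq:area}, $\int_{A_s}\Psi|w|\lesssim L\beta^2$. Hence $X\lesssim L^{5/3}\beta^2$ and $Z_L(w)\lesssim L^{4/3}\beta$.

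At $p_+$, the addition formula for the cosine gives
\[
Q(s)=2\pi\int\chi'(\sigma-s)e^{-2\sigma}\Theta(\sigma)\sin(2\vartheta(\sigma))\dd\sigma .
\]
Thus $Q\ge0$, and $Q\simeq\beta$ on $[L-L^{2/3},L]$. So this component of $n$ is nonnegative, and it is comparable to $L^2\beta$ for $y\le L^{-1/3}$. By \eqref{eq:Phi}, $|\alpha_L(w)|\gtrsim L^{4/3}\beta$. By continuity we can choose $\beta\lesssim\rho L^{-4/3}$ with $|\alpha_L(w)|=\rho$. Then $Z_L(w)\lesssim\rho$.
\end{proof}

\subsection{A solution emerging from the dipole}
Suppose that at the beginning of a step
\begin{equation}\label{eq:cone}
\rho/2\le|\alpha|\le2\rho,\qquad Z\le\rho\log L .
\end{equation}
Apply Proposition \ref{prop:step} with $b=|\alpha(0)|/\rho_0$, so that $\rho(\tau)=e^{\lambda\tau}|\alpha(0)|$. By \eqref{eq:s2}, $|\alpha|\ge\rho/4$ throughout the step, and $|\alpha(\tau)|/\rho(\tau)=1+O(\bar L^{-1/20})$. Since $(\lambda-\tilde\lambda)\tau\gtrsim\bar L^{1/24}$, estimate \eqref{eq:s1} gives $Z(\tau)\lesssim\rho(\tau)$. Hence \eqref{eq:cone} holds again at the end of the step.

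Start from Lemma \ref{lem:data} with $\ell=j$, a large integer, and repeat the step until $L<L_*$. By \eqref{eq:ode} this takes finitely many steps, and the final value of $L$ is at least $L_*/2$. Shift time so that the last step ends at $t=0$. We obtain solutions $\om_j$, and functions $\ell_j$ satisfying \eqref{eq:ode} on intervals $[-t_j,0]$ with $t_j\to\infty$, such that
\begin{equation}\label{eq:ancient}
\cN(w_j(t))\le e^{-\ell_j(t)},\qquad|\alpha_{L(\ell_j(t))}(w_j(t))|\ge\tfrac14e^{-\ell_j(t)} .
\end{equation}

The values $\ell_j(0)$ are bounded. So along a subsequence $\ell_j\to\ell$ locally uniformly, and $\om_j(t)$ converges weakly-$*$ to a solution $\om(t)$ with $|\om|\le1$. The limit $\ell$ satisfies \eqref{eq:ode} on $(-\infty,0]$. Both inequalities in \eqref{eq:ancient} pass to the limit. Indeed, $\cN$ is weakly lower semicontinuous, and $\alpha_L(w)$ is the integral of $w$ against a continuous function, supported in the corner discs, that depends continuously on $L$. Using \eqref{eq:alpha}, we conclude that
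\begin{equation}\label{eq:twosided}
L(\ell(t))^{-3/2}e^{-\ell(t)}\lesssim\|w(t)\|_{L^1}\le\cN(w(t))\le e^{-\ell(t)},\qquad t\le0 .
\end{equation}

In particular, $\om(t)\to\om_*$ in $L^1$ as $t\to-\infty$. The distribution function of $\om(t)$ is constant in time, so $\om(t)$ is equimeasurable with $\om_*$. For $\om_*=\om_S$, the rate in Theorem \ref{thm:main}(1) follows from \eqref{eq:time} and \eqref{eq:twosided}. For $k>0$, we have $L(\ell(t))=L_k$ for all sufficiently negative $t$. The rate in Theorem \ref{thm:pairs} then follows from \eqref{eq:lambda}, \eqref{eq:ode} and \eqref{eq:twosided}.

\subsection{Orbital instability}
Suppose that $\om(0)\in\cO(\om_*)$. By uniqueness, $\om(x,t)=\om(x-t\mathbf c,0)$ for a constant vector $\mathbf c$. Convergence to $\om_*$ as $t\to-\infty$ forces $\mathbf c=0$ and $\om\equiv\om_*$. This contradicts \eqref{eq:twosided}. Since the orbit is closed,
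\[
\varepsilon_0:=\tfrac12\dist_{L^1}(\om(0),\cO(\om_*))>0 .
\]
The states $\om(t)$ with $t\to-\infty$ are data arbitrarily close to $\om_*$ that later reach distance $2\varepsilon_0$ from the orbit. Hence $\om_*$ is orbitally unstable. This proves Theorem \ref{thm:main}(1), and all of Theorem \ref{thm:pairs} except its last sentence.

\subsection{The escape time}
\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Take $\om_*=\om_S$. For the upper bound, choose $t_\delta<0$ with $e^{-\ell(t_\delta)}=\delta/2$, and use $\om(t_\delta)$ as initial data. Then $T_\varepsilon(\delta)\le|t_\delta|$, and $|t_\delta|$ is given by \eqref{eq:time} with $\ell=\log(2/\delta)$. The function $\om(t_\delta)$ takes the values $0,\pm1$. It can be approximated in $L^1((1+\Psi)\mathrm dx)$ by $C_c^\infty$ functions bounded by $1$, and also by pairs of disjoint smooth patches. By continuous dependence, the upper bound holds in these classes too.

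For the lower bound, let $\om$ be any solution with $|\om|\le1$ and $\cN(w(0))\le\delta$. Define $\ell_0$ by $\rho_0=e^{-\ell_0}=\ell_0\delta$, so that $\ell_0=\log(1/\delta)+O(\log\log(1/\delta))$. By \eqref{eq:trivial}, $Z(0)\lesssim\ell_0\delta=\rho_0$. Apply Proposition \ref{prop:step} with $b=\log\bar L$. By \eqref{eq:s1} and \eqref{eq:alpha}, the hypothesis $Z(0)\le\rho_0\log\bar L$ implies
\[
Z(\tau)\lesssim e^{\lambda\tau}\rho_0\log\bar L=\rho(\tau).
\]
So the hypothesis is reproduced, and the step can be repeated as long as $L\ge L_*$. Throughout, $\|w(t)\|_{L^1}\le e^{-\ell(t)}$. Thus the solution cannot escape before $\ell$ has descended to a fixed level depending on $\varepsilon$ and $L_*$. The time this takes is given by \eqref{eq:time} with $\ell=\ell_0$, and it matches the upper bound.
\end{proof}

\section{Separated dipoles near a Sadovskii patch}\label{sec:pairs}
It remains to prove the last sentence of Theorem \ref{thm:pairs}. We add a mass penalty to the variational problem of \cite{ACJSW}. On the upper half-plane let
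\[
\cK=\Big\{0\le\om\le1:\int x_2\om\le1\Big\},\qquad E(\om)=\frac12\int\om\,\phi[\om],
\]
where $\phi[\om]$ is the Dirichlet potential of $\om$. We use the following result of \cite{ACJSW} and \cite[Theorems 1.1, 1.3 and 1.5]{QSW}: \emph{$E$ attains its maximum on $\cK$, and the odd extension of every maximizer is a Sadovskii patch.}

\begin{proposition}
There is a sequence of patch dipoles, with fluxes $k\downarrow0$, that converges in $L^1$ to an energy-maximizing Sadovskii patch $\om_S$. Their speeds converge to $c_S$.
\end{proposition}

\begin{proof}
Let $\cK_s\subset\cK$ consist of the functions that are even in $x_1$ and nonincreasing in $|x_1|$. This set is weakly-$*$ compact. The Green function satisfies $G(x,y)/x_2\le y_2/(\pi|x-y|^2)$. Together with \eqref{eq:Linf}, this gives
\[
\frac{\phi[\om](x)}{x_2}\le\frac1{\pi r^2}+C\Big(\int_{B(x,r)}\om\Big)^{1/2}\qquad(r>0).
\]
For $\om\in\cK_s$ we have $\int_{B(x,r)}y_2\om\le r/|x_1|$ if $|x_1|>r$, and $\int_{B(x,r)}\om\le1/(x_2-r)$ if $x_2>r$. So $\phi[\om]/x_2\to0$ at infinity, uniformly on $\cK_s$. The same splitting shows that weak-$*$ convergence in $\cK_s$ implies uniform convergence of $\phi[\om]/x_2$. Hence $E$ is weakly-$*$ continuous on $\cK_s$.

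For $k>0$, the functional $E(\om)-k\int\om$ therefore has a maximizer $\om_k\in\cK_s$. By Riesz's rearrangement inequality, it is also a maximizer in $\cK$. Since $E$ is convex, $\om_k$ maximizes the linear functional $\om\mapsto\int(\phi[\om_k]-k)\om$ on $\cK$. By the bathtub principle there is $c_k\ge0$ such that $\om_k=1$ where $\phi[\om_k]-c_kx_2>k$, and $\om_k=0$ where $\phi[\om_k]-c_kx_2<k$. On the remaining level set, $\om_k=-\Delta\phi[\om_k]=0$ almost everywhere.

Comparison with a maximizer of $E$ shows that $E(\om_k)\to\max_{\cK}E$ as $k\to0$. So along a sequence, $\om_k$ converges weakly-$*$ to a maximizer $\one_\Omega$, whose odd extension we call $\om_S$. Comparison with $\one_\Omega$ gives $\int\om_k\le|\Omega|$. Since $0\le\om_k\le1$, the convergence holds in $L^1$.

Suppose that $c_k$ had a limit point $c'\in[0,\infty]$ other than $c_S$. Then $\om_k$ would fail to converge to $\one_\Omega$ on the nonempty open set where $\phi[\one_\Omega]/x_2$ lies strictly between $c'$ and $c_S$. Hence $c_k\to c_S>0$. In particular, $\om_k$ has compact support for small $k$, and its odd extension is a patch dipole with flux $k$.
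\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:trace}}\label{app}
For a function $h$ on $\Gamma$ and $\xi\in\Gamma$, let
\[
\mathcal Mh(\xi)=\sup_{r>0}\frac1r\int_{\Gamma\cap B(\xi,r)}|h|\dd\cH,\qquad K^*h(\xi)=\sup_{r>0}\Big|\int_{\Gamma\setminus B(\xi,r)}K(\xi-\xi')h(\xi')\dd\cH(\xi')\Big| .
\]
On a closed connected set with $\cH(\Gamma\cap B(\xi,r))\simeq r$, both operators are bounded on $L^2(\Gamma)$, with norms depending only on the constants in this relation. For $\mathcal M$ this is the Hardy--Littlewood theorem. For $K^*$ it is David's theorem \cite{Dav}; see also \cite[Part I, Chapter 1]{DS}. We transfer $f$ to $\Gamma$ by the averaging familiar from the theory of tent spaces \cite{CMS}.

\begin{proof}[Proof of Lemma \ref{lem:trace}]
Let $J=\int d\,|f|$. For $x\notin\Gamma$ let $I_x=\Gamma\cap B(x,2d(x))$. Then $\cH(I_x)\simeq d(x)\simeq|x-\xi|$ for $\xi\in I_x$. Define
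\[
h(\xi)=\int_{\{x:\,\xi\in I_x\}}\frac{f(x)}{\cH(I_x)}\dd x,
\]
and define $\bar h\ge|h|$ in the same way with $|f|$ in place of $f$. By \eqref{eq:Linf}, $\bar h(\xi)^2\lesssim\int_{\{x:\,\xi\in I_x\}}|f|$. Integrating over $\Gamma$ gives $\|\bar h\|_{L^2(\Gamma)}^2\lesssim J$. By Fubini's theorem,
\begin{equation}\label{eq:tent}
0\le F(x)\le\inf_{I_x}F^\sharp\ \text{ for all }x\notin\Gamma\quad\Longrightarrow\quad\int|f|F\le\int_\Gamma\bar hF^\sharp\lesssim J^{1/2}\|F^\sharp\|_{L^2(\Gamma)} .
\end{equation}

Write
\[
K*f(x)=\int_\Gamma K(x-\xi)h(\xi)\dd\cH(\xi)+\int W(x,y)f(y)\dd y,
\]
where $W(x,y)$ is the average of $K(x-y)-K(x-\xi)$ over $\xi\in I_y$.

For any $\xi\in I_x$, splitting $\Gamma$ at $B(\xi,4d(x))$ bounds the first term by $K^*h(\xi)+C\mathcal Mh(\xi)$. By \eqref{eq:tent}, its integral against $|f|$ is $O(J)$.

In the second term, $\int_{B(y,4d(y))}|W(x,y)|\dd x\lesssim d(y)$. Since $|f|\le2$, the pairs with $|x-y|\le4d(y)$ contribute $O(J)$. For the other pairs, $|W(x,y)|\lesssim d(y)/|x-y|^2$. For $\xi\in I_y$, a dyadic decomposition gives
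\[
d(y)\int_{|x-y|>4d(y)}\frac{|f(x)|}{|x-y|^2}\dd x\lesssim\sup_{r>0}\frac1r\int_{B(\xi,r)}|f|\lesssim\mathcal M\bar h(\xi).
\]
The last inequality holds because $x\in B(\xi,r)$ implies $I_x\subset B(\xi,3r)$. By \eqref{eq:tent} in the variable $y$, these pairs also contribute $O(J)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACJSW} K. Abe, K. Choi, I.-J. Jeong, Y.-J. Sim and K. Woo, Existence and stability of Sadovskii vortices: from patch to smooth vortices, arXiv:2507.00910.
\bibitem{BGS} C. Bardos, Y. Guo and W. Strauss, Stable and unstable ideal plane flows, \emph{Chinese Ann. Math. Ser. B} 23 (2002).
\bibitem{CJS} K. Choi, I.-J. Jeong and Y.-J. Sim, On existence of Sadovskii vortex patch: a touching pair of symmetric counter-rotating uniform vortices, \emph{Ann. PDE} 11 (2025), Article 18.
\bibitem{CMS} R. Coifman, Y. Meyer and E. Stein, Some new function spaces and their applications to harmonic analysis, \emph{J. Funct. Anal.} 62 (1985).
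\bibitem{Dav} G. David, Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe, \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984).
\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on Uniformly Rectifiable Sets}, Amer. Math. Soc., 1993.
\bibitem{DJMW} del Pino, Juneman, Musso and Wei, Colliding Euler vortex rings and optimal vorticity growth, arXiv:2612.10609.
\bibitem{DMW} M. del Pino, M. Musso and J. Wei, Nondegeneracy of the Sadovskii vortex, arXiv:2609.13362.
\bibitem{Dri} D. G. Dritschel, A general theory for two-dimensional vortex interactions, \emph{J. Fluid Mech.} 293 (1995).
\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, On singular vortex patches, I: well-posedness issues, arXiv:1903.00833.
\bibitem{EJo} T. M. Elgindi and M. J. Jo, Cusp formation in vortex patches, arXiv:2504.02705.
\bibitem{GHS} Y. Guo, C. Hallstrom and D. Spirn, Dynamics near an unstable Kirchhoff ellipse, \emph{Comm. Math. Phys.} 245 (2004).
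\bibitem{HT} D. Huang and J. Tong, Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation, arXiv:2406.09849.
\bibitem{KS} A. Kiselev and V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, \emph{Ann. of Math.} 180 (2014).
\bibitem{LSZ} Z. Li, P. Song and T. Zhou, On the stability of Lamb--Chaplygin dipole for the 2D Euler equation, arXiv:2605.01491.
\bibitem{Lin} Z. Lin, Nonlinear instability of ideal plane flows, \emph{Int. Math. Res. Not.} (2004).
\bibitem{LW} P. Luzzatto-Fegiz and C. H. K. Williamson, Determining the stability of steady two-dimensional flows through imperfect velocity-impulse diagrams, \emph{J. Fluid Mech.} 706 (2012).
\bibitem{MB} A. Majda and A. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge Univ. Press, 2002.
\bibitem{MK} V. G. Makarov and Z. Kizner, Stability and evolution of uniform-vorticity dipoles, \emph{J. Fluid Mech.} 672 (2011).
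\bibitem{NV} F. P. Numero and P. Ventura, Linear stability of the Lamb--Chaplygin dipole, arXiv:2606.09775.
\bibitem{Pie} R. T. Pierrehumbert, A family of steady, translating vortex pairs with distributed vorticity, \emph{J. Fluid Mech.} 99 (1980).
\bibitem{QSW} G. Qin, Y.-J. Sim and K. Woo, Geometric rigidity of variational Sadovskii vortices, arXiv:2612.16260.
\bibitem{Sad} V. S. Sadovskii, Vortex regions in a potential stream with a jump of Bernoulli's constant at the boundary, \emph{J. Appl. Math. Mech.} 35 (1971).
\bibitem{ST} P. G. Saffman and S. Tanveer, The touching pair of equal and opposite uniform vortices, \emph{Phys. Fluids} 25 (1982).
\end{thebibliography}

\end{document}
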